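\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{mcorollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Self-bumping without exotic convergence]{Self-bumping without exotic convergence in quasi-Fuchsian spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which quasi-conformal deformation spaces on the boundary of a quasi-Fuchsian space contain self-bumping points.
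If a Kleinian surface group has a geometrically finite end which is neither the whole surface nor a thrice-punctured sphere, then self-bumping occurs, and local connectivity fails, on an open dense subset of its quasi-conformal deformation space.
This disproves Ohshika's conjecture on b-groups without isolated parabolic loci.
An example in genus four shows that the open dense subset need not be the whole deformation space.
\end{abstract}
\maketitle

\section{Introduction}
The ending lamination theorem classifies the points of the space $AH(S)$ of Kleinian surface groups, but does not tell us how the quasi-Fuchsian space $QF(S)$ is attached to them.
Using the wrapping construction of Anderson--Canary \cite{AC}, McMullen \cite{Mc} found points where $QF(S)$ bumps itself; see also Bromberg--Holt \cite{BH}.
Bromberg \cite{Brom} and Magid \cite{Mg} then proved that $AH(S)$ is not locally connected.
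All these examples come from wrapping.
For the once-punctured torus, Ito \cite{Ito} showed that the self-bumping points are exactly the limits of wrapped, or exotically convergent, sequences.

In the other direction, Brock--Bromberg--Canary--Minsky \cite{BBCM1} and Ohshika \cite{Oh} ruled out self-bumping at quasi-conformally rigid groups; see \cite{BBCLM} for further work in this direction.
Ohshika also considered groups without isolated parabolic loci.
He proved that a b-group of this kind is never an exotic limit, and that two sequences converging to it can be joined by arcs staying near its quasi-conformal deformation space \cite[Theorems 7 and 8]{Oh}.
He conjectured that there is no self-bumping at such a b-group, and proved this when its other geometrically finite ends are thrice-punctured spheres.
The divergence theorems of \cite{Oh} have since been completed by Brock--Bromberg--Canary--Lecuire \cite{BBCL}, but as far as we know the conjecture has remained open.

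We shall show that the conjecture fails in every quasi-conformal deformation space for which it had not been proved.
More generally, whenever a group has a geometrically finite end other than $S$ or a thrice-punctured sphere, $QF(S)$ bumps itself along an open dense subset of its quasi-conformal deformation space, whatever the other ends are (Theorem \ref{main}).
This holds inside Bers slices too, where it contains the failure of local connectivity conjectured in \cite{Brom}.
We deduce a complete list of the deformation spaces free from self-bumping (Theorem \ref{classification}).
One may then expect that in Theorem \ref{main} every point is a self-bumping point.
Theorem \ref{exception} shows that this is false.
We do not have a description of the exceptional points in general.

The method is as follows.
A geometric limit of the type studied by Kerckhoff--Thurston \cite{KT} and Brock \cite{BrI} contains a second surface group, lying above the algebraic limit.
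The possible second groups form the discrete locus in a fibre of a holomorphic map, and a compact piece separated from the rest of this locus causes self-bumping.
This idea is due to Bromberg \cite{Brom}, who obtained the compact pieces from wrapping.
Our main step, Proposition \ref{islands}, produces them near a cusp for \emph{every} non-constant holomorphic function.
Its proof magnifies neighbourhoods of cusps into Maskit slices; compare Ito \cite{Ito2} for such magnifications in dimension one.

\section{Preliminaries}
\subsection{Generalities}
Let $S$ be an oriented hyperbolic surface of finite area, and $d\geq1$ the complex dimension of its Teichm\"uller space $\T(S)$.
The space $AH(S)$ is closed in the variety $X(S)$ of $\mathrm{PSL}_2\C$-characters which are parabolic at the punctures.
Curves are simple, essential and non-peripheral.

An \emph{end invariant} consists of a multicurve and, on each complementary component, either a point of its Teichm\"uller space or a filling lamination.
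In particular a pants decomposition is an end invariant.
By \cite{BCM,OhE}, two end invariants $\nu^-,\nu^+$ sharing no curve or lamination are the lower and upper invariants of a unique group $[\nu^-,\nu^+]\in AH(S)$.
Every group arises in this way, and $QF(S)$ is dense.
A mapping class acts by $g[\nu^-,\nu^+]=[g\nu^-,g\nu^+]$.
By the covering theorem \cite{Ca}, the curves and laminations in the invariants of a restriction $\rho|W$ to a subsurface are those of $\rho$ lying inside $W$, on the same sides.

Varying the conformal structures of $\rho$, we get its quasi-conformal deformation space $QH(\rho)$.
It is parametrised holomorphically by a product of Teichm\"uller spaces.
On such products we use the supremum of the Teichm\"uller metrics.
The Bers slice $B_X$ is $\{[X,Z]\mid Z\in\T(S)\}$, and a \emph{b-group} is a group exactly one of whose invariants lies in $\T(S)$.
A parabolic curve is \emph{isolated} if the ends adjacent to it are geometrically finite.
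We call a geometrically finite end \emph{flexible} if it is neither $S$ nor a thrice-punctured sphere.
The space $QF(S)$ \emph{bumps itself} at $\rho$ if it meets every sufficiently small neighbourhood of $\rho$ in a disconnected set, and similarly for $B_X$.

\subsection{Convergence}
A measured lamination is \emph{null} in $\rho$ if each of its components is a parabolic curve or an ending lamination of $\rho$.
It is \emph{maximal} if its support contains that of every measured lamination not crossing it.
We shall use the following facts and their mirror images.
In (C3)--(C7) we assume that $\rho_i=[\nu_i^-,\nu_i^+]$ converges to $\rho$.
\begin{enumerate}[(C1)]
\item (Bers \cite{Be}.) The length in $\rho$ of a lamination on a geometrically finite end is at most twice its length in the conformal structure of the end. The groups with a given upper invariant $Z\in\T(S)$ form a compact set.
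\item (Thurston \cite[Theorem 6.3]{Th}.) If measured laminations $\lambda_i,\lambda_i'$ have bounded length in $\rho_i$ and converge to a pair binding $S$, then $\{\rho_i\}$ is precompact.
\item (Brock \cite{BrC}.) If $\lambda_i\to\lambda$ and the length of $\lambda_i$ in $\rho_i$ tends to $0$, then $\lambda$ is null in $\rho$. In particular, a limit of $\nu_i^+\in\T(S)$ on the Thurston boundary is null.
\item (\cite[Theorem 1.1]{BBCM2}.) A lamination filling a subsurface $W$ is an upper ending lamination of $\rho$ if and only if the projections of $\nu_i^+$ to the curve complex of $W$ converge to it.
\item (Cf.\ \cite{Be,Ab}.) Suppose that the conformal structures of $\nu_i^+$ converge on a subsurface $W$ to $Y\in\T(W)$, the curves of $\partial W$ being pinched in the limit. Then $W$ is an upper end of $\rho$ with structure $Y$. Indeed, the equivariant Riemann maps subconverge to a univalent map whose image is precisely invariant under $\pi_1(W)$.
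\item Suppose that the upper invariants of $\rho_i$ and $\rho$ lie in $\T(S)$, and their lower invariants have the same curves and laminations. Then the upper invariants converge, because the limit sets do \cite[Theorem 3.1]{AC2}.
\item (\cite[Theorems 1.1 and 1.2]{BBCL}.) Fix a complete marking. Let $m(\nu,c)$ be the supremum of $1/\mathrm{length}_\nu(c)$ and of the distances between the projections of $\nu$ and of the marking to subsurfaces, annuli included, with $c$ on their boundaries. After passing to a subsequence, $c$ is parabolic in $\rho$ if and only if one of $m(\nu_i^\pm,c)$ is unbounded. If only one is unbounded, $c$ lies on the corresponding side.
\end{enumerate}
We write $\nu_i\to\nu$ when the $\nu_i$ have the same curves and laminations as $\nu$ and their conformal structures converge to those of $\nu$.

\begin{lemma}\label{compact}
Let $\rho_i=[\nu_i,\nu_i^+]$ with $\nu_i\to\nu$.
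Suppose that $\lambda_i$ has bounded length in $\rho_i$ and converges to a maximal lamination $\lambda$ having no component in common with $\nu$.
Then $\{\rho_i\}$ is precompact, and its limits have lower invariant $\nu$.
\end{lemma}
\begin{proof}
Extend the curves and laminations of $\nu$ to a maximal lamination by adding filling laminations, different from the components of $\lambda$, on the geometrically finite pieces.
The result has bounded length by (C1), and binds $S$ with $\lambda$.
Apply (C2), (C4) and (C5).
\end{proof}

\subsection{Beltrami differentials}
The first lemma underlies Thurston's contraction property of skinning maps (see \cite{McI}).

\begin{lemma}\label{linefield}
Let $\beta$ be a Beltrami differential invariant under a non-elementary Kleinian group $\Gamma$, and $\Delta$ a domain meeting its limit set.
Then $\beta|\Delta$ is not of the form $k\bar\varphi/|\varphi|$ with $k>0$ and $\varphi$ holomorphic.
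\end{lemma}
\begin{proof}
Otherwise $\beta$ is continuous and non-zero at the attracting fixed point of a loxodromic element, which we normalise as $z\mapsto\lambda z$.
From $\beta(z)=\beta(\lambda^nz)(\bar\lambda/\lambda)^n$ we see that $\beta$ is a non-zero constant on $\C$.
Then $\Gamma$ fixes $\infty$, a contradiction.
\end{proof}

We identify $\mathfrak{sl}_2\C$ with the quadratic vector fields on the sphere.
A cocycle $u:\Gamma\to\mathfrak{sl}_2\C$ is \emph{quasi-conformal} if $u(\gamma)=\gamma_*\xi-\xi$ for a continuous vector field $\xi$ with $\bar\partial\xi\in L^\infty$.
For finitely generated $\Gamma$, the invariant differential $\bar\partial\xi$ is supported on the domain of discontinuity \cite{Su}.
The tangent vector which it defines in the Teichm\"uller space of the conformal boundary depends only on the class of $u$, by the injectivity of the Bers map.

\begin{lemma}\label{cocycle}
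A cocycle $u$ on a Kleinian surface group $\Gamma$ is quasi-conformal if its restriction to the subgroup of each end of the non-cuspidal part of $\HH^3/\Gamma$ is.
\end{lemma}
\begin{proof}
The visual metric from $x\in\HH^3$ gives an $L^2$-norm on vector fields.
Call $k:\HH^3\to\mathfrak{sl}_2\C$ \emph{Lipschitz} if $dk_x$ is uniformly bounded in these norms.
Given $\xi$ with $\bar\partial\xi$ bounded, let $k(x)$ be its orthogonal projection to $\mathfrak{sl}_2\C$.
This is Lipschitz, since the fields with $\|\bar\partial\xi\|_\infty\le1$ are compact modulo $\mathfrak{sl}_2\C$.

Conversely, let $k$ be Lipschitz, and use coordinates $(z,h)$ on the upper half-space.
Moving $(z,h)$ by unit distance changes $k(z,h)$ by $O(h)$ on the disc of radius $2h$ about $z$.
Hence $\xi(z)=\lim_{h\to0}k(z,h)(z)$ exists and is $O(h)$-close to a polynomial on each disc of radius $h$.
Mollifying at scale $h$ gives $\bar\partial\xi\in L^\infty$.
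Both constructions are natural under M\"obius transformations.
It therefore suffices to find a Lipschitz $k$ with $\gamma_*k-k=u(\gamma)$.

By assumption there is such a $k$ over each end.
Normalise a cusp as $\{h\ge h_0\}/(z\sim z+1)$.
Its two sides $\Im z\to\pm\infty$ carry the solutions $k_1,k_2$ of the adjacent ends.
We interpolate between them on $\{|\Im z|\le h\}$ by a cut-off function of $\Im z/h$, and extend over the remaining compact set by a partition of unity.
The result is Lipschitz provided that $k_1-k_2$ is bounded along the ray $\{(0,h)\}$.

Write its value there as $(a+bz+cz^2)\partial_z$, whose norm is comparable to $|a|/h+|b|+|c|h$.
The difference $k_1-k_2$ is Lipschitz and equivariant under $z\mapsto z+1$.
Comparing its values at $(0,h)$ and $(\lfloor h\rfloor,h)$ bounds $|c|h$ and $|b|$.
Since $da/dh$ is bounded, so is $|a|/h$.
\end{proof}

\section{The main results}
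\subsection{Self-bumping at groups with flexible ends}
\begin{theorem}\label{main}
Suppose that $\rho\in AH(S)$ has a flexible end.
Then there is an open dense subset of $QH(\rho)$ at each point of which $QF(S)$ bumps itself and $AH(S)$ is not locally connected.
Every sufficiently small neighbourhood of such a point meets $QF(S)$ in infinitely many components.

If the lower invariant of $\rho$ is $X\in\T(S)$, the same holds for $B_X$ and its closure on an open dense subset of $QH(\rho)\cap\overline{B_X}$.
\end{theorem}

When $d\ge3$, some curve divides $S$ into two pieces neither of which is a pair of pants.
Putting a filling lamination on one piece and a conformal structure on the other, we get an upper invariant giving counterexamples to Ohshika's conjecture.

\begin{mcorollary}
If $d\geq3$, for instance if $S$ is closed, then $QF(S)$ bumps itself at some geometrically infinite b-groups without isolated parabolic loci.
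Such groups exist on the boundary of every Bers slice.
\end{mcorollary}

\subsection{Deformation spaces without self-bumping}
The sufficiency of the following conditions is \cite[Corollaries 9 and 10]{Oh}; see also \cite[Theorem 1.3]{BBCM1}.
What we prove is their necessity.

\begin{theorem}\label{classification}
Let $\rho\in AH(S)\setminus QF(S)$.
Then $QF(S)$ bumps itself at no point of $QH(\rho)$ if and only if either
\begin{enumerate}
\item every geometrically finite end of $\rho$ is a thrice-punctured sphere, or
\item $\rho$ is a b-group with neither flexible ends nor isolated parabolic curves.
\end{enumerate}
\end{theorem}

\subsection{Exceptional points}
\begin{theorem}\label{exception}
If $S$ is closed of genus four, there is a geometrically finite b-group with flexible ends at which neither $QF(S)$ nor its Bers slice bumps itself.
\end{theorem}

\section{Twist coordinates}
\subsection{Twisting along a curve}
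Suppose that $\rho(c)$ is close to a parabolic element, and write $\tr^2\rho(c)=4\cos^2(\pi\sqrt t)$ with $t$ small.
We may assume that $\rho(c)=\exp E$, where $E=\left(\begin{smallmatrix}0&1\\-\pi^2t&0\end{smallmatrix}\right)$.
To \emph{twist} $\rho$ along $c$ by $z\in\C$ is to change the gluing along $c$ by $\exp(zE)$.
Twisting by $1$ is the action of a Dehn twist $T_c$.
If $t\neq0$, twisting by $\omega=t^{-1/2}$ does nothing.
For $\rho\in AH(S)$ this number is not real, and we take $\Im\omega>0$.

\begin{lemma}[cf.\ \cite{MS}]\label{polynomial}
If $c$ is parabolic in $\rho\in AH(S)$ and $\gamma$ crosses $c$, then the squared trace of $\gamma$ in the twist of $\rho$ by $z$ is a non-constant polynomial in $z$.
\end{lemma}
\begin{proof}
The image of $\gamma$ is $\exp(zE_1)\cdots\exp(zE_r)\rho(\gamma)$, where the nilpotent matrices $E_j$ correspond to the lifts of $c$ crossed by a period of the axis of $\gamma$.
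Let $v_j$ span the kernel of $E_j$, and set $v_{r+1}=\rho(\gamma)v_1$.
The coefficient of $z^r$ in the trace is a non-zero multiple of $\prod_j\det(v_j,v_{j+1})$.
It does not vanish, since distinct lifts have distinct parabolic fixed points.
\end{proof}

\subsection{Maskit slices}\label{Maskit}
Let $Q=\{c_1,\dots,c_d\}$ be a pants decomposition.
Representations of a pair of pants near the thrice-punctured sphere group are parametrised by their three values of $t$.
Gluing these and twisting by $\tau_k$ along $c_k$, we get a local biholomorphism
\[
\Phi=\Phi_Q:\{t\in\C^d\mid |t|<\epsilon_0\}\times\C^d\to X(S),
\]
a version of the complex Fenchel--Nielsen coordinates.
Writing $T^n=\prod T_{c_k}^{n_k}$ for $n\in\Z^d$, we have
\begin{equation}\label{periods}
\begin{gathered}
T^n\Phi(t,\tau)=\Phi(t,\tau+n),\\
\Phi(t,\tau)=\Phi(t,\tau')\iff \tau_k-\tau_k'\in\Z\omega_k\text{ for all }k,
\end{gathered}
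\end{equation}
where $\Z\omega_k$ means $\{0\}$ if $t_k=0$.
We identify $L_Q=\Phi(\{0\}\times\C^d)$ with $\C^d$.
It contains every group of $AH(S)$ in which $Q$ is parabolic.

We normalise $\tau$ so that real points of $L_Q$ preserve a circle.
Then complex conjugation exchanges the upper and lower invariants.
The restriction to the union of the pants adjacent to $c_k$ depends only on $\tau_k$.
For real $\tau_k$ it cannot be discrete and faithful, as it preserves a circle and contains a Fuchsian lattice with infinite index.
By periodicity, there is $\kappa>0$ such that
\begin{equation}\label{wall}
|\Im\tau_k|\ge\kappa\quad\text{on }L_Q\cap AH(S).
\end{equation}

The \emph{Maskit slice} consists of the groups $[Q,Z]$ with $Z\in\T(S)$, whose coordinates we denote by $\tau(Z)$.
We choose the direction of twisting so that $\Im\tau_k(Z)>0$.
By plumbing \cite{Kra,Ma}, there is $K_0$ such that each $\tau$ with all $\Im\tau_k>K_0$ is $\tau(Z)$ for some $Z$, and this $Z$ contains an annulus of modulus at least $\Im\tau_k-K_0$ around $c_k$.

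\subsection{Iteration of Dehn twists}
\begin{lemma}\label{twist}
Let $J\subset\{1,\dots,d\}$ and $\nu_i\to\nu$, where $c_k$ is a curve of $\nu$ exactly when $k\notin J$.
Let $n=n(i)\in\Z^d$ satisfy $|n_k|\to\infty$ for $k\in J$ and $n_k=0$ otherwise.
Then for $Z\in\T(S)$ and large $i$ we have $[\nu_i,T^nZ]=\Phi(t^i,\sigma^i)$, where $t^i\to0$ and
\begin{align*}
\sigma_k^i&\to\sigma_k^*,\qquad \omega_k^i-n_k\to\tau_k(Z)-\sigma_k^*&&(k\in J),\\
\sigma_k^i&\to\tau_k(Z)&&(k\notin J).
\end{align*}
The numbers $\sigma_k^*$ are independent of $Z$.
If $J=\{1,\dots,d\}$, the limit is $[\nu,Q]$.
\end{lemma}
\begin{proof}
Extend $\bigcup_{k\in J}c_k$ to a maximal lamination by generic filling laminations.
Its length on $T^nZ$ is constant, so Lemma \ref{compact} applies.
If $k\in J$ and $\gamma$ crosses only $c_k$ in $Q$, then (C3) applied to $T^n\gamma/|n_k|$ shows that $c_k$ is parabolic in any limit, necessarily upper.
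Thus we can take $t^i\to0$ and $\sigma^i$ bounded.
The end invariants of the restrictions of a limit to the components of $S\setminus\bigcup_{k\notin J}c_k$ are now determined, and hence so is $\sigma_k^*$ for $k\in J$.

By (C1), $T^{-n}[\nu_i,T^nZ]$ converges to $[Q,Z]$.
It therefore equals $\Phi(t^i,\tau^i)$ with $\tau^i\to\tau(Z)$.
By \eqref{periods}, $\sigma^i_k=\tau_k^i$ for $k\notin J$, whereas for $k\in J$
\[
\tau_k^i+n_k-\sigma_k^i=m_k^i\omega_k^i,\qquad m_k^i\in\Z.
\]
It remains to show that $m_k^i=1$ for large $i$.
All this is uniform as $Z$ moves along a compact path, so $m_k^i$ is constant along the path by continuity.
We may thus assume that all the $\Im\tau_k(Z)$ are large.
The plumbing annulus around $c_k$ embeds in the quotient torus $\C/(\Z+\Z\omega_k^i)$ of the element representing $c_k$, in a class $1+l\omega_k^i$.
Its modulus is therefore at most $\Im\omega_k^i$, and $\Im\omega_k^i\ge\Im\tau_k(Z)-K_0$.
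Comparing imaginary parts above gives $0<m_k^i<2$.
\end{proof}

\section{Slices over the upper ends}\label{slices}
Fix $\rho=[\nu^-,\nu^+]$ whose upper multicurve $C$ is non-empty.
Let $F$ be the union of its upper flexible ends.
For $Y\in\T(F)$, let $\rho_Y$ be obtained from $\rho$ by giving $F$ the structure $Y$.
Extend $C$ to a multicurve $\hat C$ by pants decompositions of the upper degenerate ends.
Restrictions to $F$ are understood component by component.

The \emph{slice} $L$ is the set of representations which agree with some $\rho_Y$ on $F$, and with the thrice-punctured sphere group on the other components of $S\setminus\hat C$.
It is a complex manifold of dimension $d$, fibred over $\T(F)$.
Each fibre is an affine space parametrised by the twists along $\hat C$.
Let $L^\circ$ consist of the groups in $L\cap AH(S)$ with upper invariant in $\T(S)$.
If $\nu^+$ is a pants decomposition $P$, then $L=L_P$ and $L^\circ$ is the Maskit slice.

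Call $\nu$ \emph{admissible} if it is a point of $\T(S)$, a lamination filling $S$, or a pants decomposition each of whose curves crosses $\hat C$.
Let $\nu_Y$ be the end invariant formed by $\hat C$ and the lower invariants of $\rho_Y|F$.
For admissible $\nu$, set $R_\nu(Y)=[\nu_Y,\nu]$.
The upper invariant of $R_\nu(Y)|F$ is a point $f_\nu(Y)\in\T(F)$, which depends holomorphically on $Y$.

\begin{lemma}\label{fixed}
Let $\nu$ and $\nu_k$ be admissible.
\begin{enumerate}
\item $\|df_\nu\|<1$ everywhere. In particular $f_\nu$ has at most one fixed point.
\item The fibre over $Y$ contains a group with upper invariant $\nu$ if and only if $f_\nu(Y)=Y$. The group is then $R_\nu(Y)$.
\item If $R_{\nu_k}\to R_\nu$ pointwise and $f_\nu(Y)=Y$, then for large $k$ the map $f_{\nu_k}$ has a fixed point $Y_k$, with $Y_k\to Y$ and $R_{\nu_k}(Y_k)\to R_\nu(Y)$.
\item $L^\circ$ meets every fibre and is open. It is also open in the family of slices obtained by varying the conformal structures of $\nu^-$.
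\end{enumerate}
\end{lemma}
\begin{proof}
(1) The derivative of $Y\mapsto\nu_Y$ is given by restricting Beltrami differentials, so has norm at most $1$.
A unit vector thus gives an $R_\nu(Y)$-invariant differential $\beta$ with $\|\beta\|_\infty\le1$.
Its image under $df_\nu$ is represented by the restrictions of $\beta$ to the upper invariant domains of $R_\nu(Y)|F$.
These domains meet the limit set of $R_\nu(Y)$, since no component of $F$ is an upper end of this group.
By Lemma \ref{linefield}, the restrictions have Teichm\"uller norm less than $1$.

(2) Compare the end invariants of the restrictions to $F$.

(3) By (C6) and (1), $f_{\nu_k}\to f_\nu$ locally uniformly.
Each small closed ball about $Y$ is therefore eventually mapped into itself by $f_{\nu_k}$.

(4) When the twists have large positive imaginary parts, Maskit's combination theorems \cite[Chapter VII]{Ma} plumb the upper conformal boundaries of the pieces into one surface, giving a point of $L^\circ$.
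By (1), a fixed point of $f_Z$ persists and moves continuously when $Z\in\T(S)$ and the conformal structures of $\nu^-$ are perturbed.
Since $\dim L=d$, openness follows from invariance of domain.
\end{proof}

A \emph{cusp} of $L$ of type $Q$ is a group in $L\cap AH(S)$ whose upper invariant is an admissible pants decomposition $Q$.

\begin{lemma}\label{cusps}
In any fibre, consider the line segments from $L^\circ$ to the complement of $AH(S)$.
They form a non-empty open set, and on almost every one of them the first point outside $L^\circ$ is a limit of cusps of $L$.
\end{lemma}
\begin{proof}
By Lemmata \ref{polynomial} and \ref{fixed}(4), the squared trace of a curve crossing $\hat C$ is a non-constant polynomial on the fibre.
It takes elliptic values, which gives the first assertion.
Moreover, almost every segment avoids all the hypersurfaces where such a curve is parabolic.
Let $q$ be its first point outside $L^\circ$, lying over $Y$.
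Then $q\in AH(S)$ has lower invariant $\nu_Y$ by (C4) and (C5), and has no upper parabolic curve.
Hence $q=R_\mu(Y)$ for a lamination $\mu$ filling $S$.

Take pants decompositions $Q_k$ containing curves which converge projectively to a measure on $\mu$.
They are eventually admissible, and $R_{Q_k}\to R_\mu$ pointwise by Lemma \ref{compact} and (C3).
Apply Lemma \ref{fixed}(3).
\end{proof}

For Maskit slices, the next lemma is known; see Choi--Series \cite{CS}.

\begin{lemma}\label{transverse}
At a cusp of type $Q$, the parameters $t_1,\dots,t_d$ of the curves of $Q$ are local coordinates on $L$.
\end{lemma}
\begin{proof}
Let $v$ be a tangent vector with $dt(v)=0$, let $u$ be its cocycle, and let $\dot Y$ be its projection to $\T(F)$.
The cocycle is trivial on the upper ends, which are pairs of pants with stationary boundary traces.
It is quasi-conformal on $F$, being tangent to $\rho_Y|F$, and hence on every lower end.
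By Lemma \ref{cocycle}, $u$ is induced by a Beltrami differential $\beta$ on the conformal boundary.

We compare the two descriptions of $u|F$.
The lower components show that $\beta$ represents the derivative of $\nu_Y$ along $\dot Y$, so that $u=dR_Q(\dot Y)$.
The upper components then give $df_Q(\dot Y)=\dot Y$.
By Lemma \ref{fixed}(1), $\dot Y=0$ and $u$ is a coboundary.
The twist cocycles along $\hat C$ are independent in cohomology by the Mayer--Vietoris sequence, so $v=0$.
\end{proof}

\section{Islands}
\begin{definition}
Let $h$ be a continuous function on an open subset of a slice $L$.
An \emph{island} of $h$ is a pair $(U,p)$, where $U$ is open and relatively compact in the domain of $h$, $p\in U\cap L^\circ$, and $h(p)\notin h(\partial U\cap AH(S))$.
\end{definition}

\begin{proposition}\label{islands}
Every non-constant holomorphic function on a connected neighbourhood of a cusp of a slice has an island.
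\end{proposition}

The proof occupies this section.
We shall show that a counterexample would leave every linear function on every $L_P$ without islands, and shall construct one linear function having an island.

\subsection{Magnification}\label{transfer}
Islands can be transferred as follows.
Let $(U,p)$ be an island of $h$ in $L$, and $j_n$ injective holomorphic maps from a neighbourhood of $\overline U$ to a slice $L'$.
Suppose that
\begin{enumerate}[(i)]
\item $g_nj_n$ converges uniformly to the inclusion in $X(S)$, for some mapping classes $g_n$;
\item $j_n(p_n)\in L'^\circ$ for some $p_n\to p$;
\item $h_n\circ j_n\to h$ uniformly.
\end{enumerate}
Then $(j_n(U),j_n(p_n))$ is an island of $h_n$ for large $n$.
Otherwise there would be $x_n\in\partial U$ with $j_n(x_n)\in AH(S)$ and $h_nj_n(x_n)=h_nj_n(p_n)$.
A limit $x$ would lie in $\partial U\cap AH(S)$ and satisfy $h(x)=h(p)$.

Let $\N_P$ be the set of row vectors $b\in\C^d$ for which $b\cdot\tau$ has no island on $L_P$.
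By the above, it is a closed cone.
Let $\N_P^\R$ consist of those $b$ with $bD\in\N_P$ for all real diagonal matrices $D$.

Let $h(t)$ be a non-constant holomorphic germ at a cusp of type $Q$ of some slice.
Set
\[
H_k(u)=-u_k^2\frac{\partial}{\partial u_k}h(u_1^2,\dots,u_d^2),
\]
a power series divisible by $u_k^3$.
Give each $u_k$ a weight $w_k>0$.
Let $e$ be the least weighted degree of a monomial occurring in $H_1,\dots,H_d$, and let $b_k(u)$ be the part of $H_k$ of degree $e$.

\begin{lemma}\label{zoom}
If $h$ has no island in some neighbourhood of the cusp, then $b(\theta)\in\N_Q$ for all $\theta\in\R^d$.
In particular, if $dh(0)\neq0$ then $dh(0)\in\N_Q^\R$.
\end{lemma}
\begin{proof}
By Lemma \ref{transverse}, the slice is locally $\{\Phi(t,G(t))\}$ with $G$ holomorphic.
Set $\sigma^*=G(0)$.
For $n\in\Z^d$ with all $|n_k|\to\infty$, let $j_n(\tau)$ be the point with $t_k=(n_k+\tau_k-\sigma_k^*)^{-2}$.
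By \eqref{periods},
\[
T^{-n}j_n(\tau)=\Phi(t,\tau+G(t)-\sigma^*)\to\Phi(0,\tau)
\]
locally uniformly on $\C^d$, which is (i).
By Lemmata \ref{twist} and \ref{fixed}(3), for $Z\in\T(S)$ the slice contains groups with upper invariants $T^nZ$ converging to the cusp.
By Lemma \ref{twist} again, they are $j_n(p_n)$ with $p_n\to\tau(Z)$, which is (ii).

As $\N_Q$ is closed, we may assume that all $\theta_k\ne0$.
Take $n_k=\lfloor N^{w_k}/\theta_k\rfloor$ with $N\to\infty$.
Then $\partial(h\circ j_n)/\partial\tau_k=H_k(u)$, where
\[
u_k=(n_k+\tau_k-\sigma_k^*)^{-1}=N^{-w_k}(\theta_k+o(1)).
\]
Thus $N^e(h\circ j_n-h(j_n(0)))$ converges to $b(\theta)\cdot\tau$, and an island of the latter would give one of $h$.
For the last assertion take all $w_k=1$, so that $b_k(\theta)=-2\theta_k^3\,\partial_kh(0)$.
\end{proof}

For pants decompositions $P,Q$ with no common curve, let $A_{PQ}$ be the invertible matrix $\partial\tau/\partial t$ at the cusp $[P,Q]$ of $L_P$.
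The lemma gives
\begin{equation}\label{step}
0\neq b\in\N_P\implies bA_{PQ}\in\N_Q^\R .
\end{equation}

\subsection{A linear function with an island}
\begin{lemma}\label{seed}
There is a pants decomposition $P$ with $\N_P\ne\C^d$.
\end{lemma}
\begin{proof}
Fix $Q$.
Apply Lemma \ref{cusps} to segments in $L_Q$ along which $\Im\tau_k$ stays large for $k<d$, while $\Im\tau_d$ goes from a large value to nearly $0$.
Taking the mirror image of a resulting cusp, we get $[P,Q]=\Phi_Q(0,\sigma^*)$ for which the numbers $y_k=-\Im\sigma_k^*$ are as large as we like for $k<d$, and $y_d\ge\kappa$ by \eqref{wall}.
Set $\eta_k^0=y_k+K_0+1$.
We can therefore arrange that
\begin{equation}\label{gain}
\sum_k(y_k/\eta_k^0)^2>d-1+2\epsilon\quad\text{for some }\epsilon>0.
\end{equation}

Since $A_{PQ}$ is invertible, some affine function on $L_P$ has the expansion $h=\sum27y_k^2t_k+O(|t|^2)$ at this cusp.
Take $r>3\max\eta_k^0$ with $27y_k^2/r^2<\epsilon$ for all $k$.
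For large $N$, define a box $U_N\subset L_P$ by
\[
t_k=\omega_k^{-2},\qquad\omega_k=N\xi_k+i\eta_k,\qquad y_k<\xi_k<r,\quad y_k<\eta_k<r.
\]
Uniformly in $(\xi,\eta)$, we have
\[
-N^3\Im(e^{i/N}h)\to\sum_k\psi_k,\qquad \psi_k=27y_k^2\Bigl(\frac{2\eta_k}{\xi_k^3}-\frac1{\xi_k^2}\Bigr).
\]
Here $\psi_k\ge-(y_k/\eta_k)^2\ge-1$, and the first inequality is an equality when $\xi_k=3\eta_k$.
On the faces $\xi_k=y_k$, $\xi_k=r$ and $\eta_k=r$ we have $\psi_k\ge-\epsilon$, so the sum is at least $-(d-1)-\epsilon$.

The face $\eta_k=y_k$ misses $AH(S)$ for large $N$.
Indeed, applying $T^{-n}$ with $n=\lfloor\Re\omega\rfloor$ to one of its points gives $\Phi_Q(t,G(t)+\omega-n)$.
These accumulate only at points of $L_Q$ with $\Im\tau_k=0$, which are excluded by \eqref{wall}.

Finally take $Z$ with all $\Im\tau_k(Z)=K_0+1$, and set $n_k=\lfloor3N\eta_k^0\rfloor$.
By Lemma \ref{twist}, the coordinates $(\xi_k,\eta_k)$ of $p_N=[P,T^nZ]$ tend to $(3\eta_k^0,\eta_k^0)$.
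There the sum is less than $-(d-1)-2\epsilon$ by \eqref{gain}.
Hence $(U_N,p_N)$ is an island of $h$ for large $N$.
\end{proof}

\subsection{Propagation}
\begin{lemma}\label{support}
If some $\N_P$ contains a non-zero vector, then some $\N_P^\R$ contains a vector with no zero entry.
\end{lemma}
\begin{proof}
Among all $P$ and $b\in\N_P^\R$, choose $b$ whose support $J$ has the largest size $m$.
By \eqref{step}, $m\ge1$.
Suppose that $m<d$, and take $Q$ each of whose curves crosses every curve of $P$.
The vectors $bDA_{PQ}\in\N_Q^\R$ span a space of dimension $m$.
Their support $I$ for generic $D$ thus has at least, and so exactly, $m$ elements.

We claim that some $\tau_j$ with $j\in J$ is non-constant on the germ $\{t_i=0,\ i\in I\}$ at $[P,Q]$.
Otherwise this germ, of dimension $d-m$, would be open in an affine space on which the $\tau_j$ with $j\in J$ are constant.
The curves of $Q$ indexed by $I$ would then stay parabolic under twists along a curve of $P$ with index outside $J$, contradicting Lemma \ref{polynomial}.

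Hence, for generic $D$, the function $h=bD\cdot\tau$ is non-constant on this germ, and $dh(0)$ has support $I$.
Use the weights $w_i=s$ for $i\in I$ and $w_k=1$ for $k\notin I$.
Each $H_i$ with $i\in I$ has lowest term a multiple of $u_i^3$, of degree $3s$.
The least degree occurring in the $H_k$ with $k\notin I$ is continuous in $s$, at least $3$, and bounded above by the non-constancy just noted.
We choose $s$ so that it equals $3s$.
Then $b_i(\theta)$ is a non-zero multiple of $\theta_i^3$ for $i\in I$, and some $b_k(\theta)$ with $k\notin I$ is non-zero and divisible by $\theta_k^3$.

These $m+1$ polynomials are linearly independent.
If $Q'$ shares no curve with $Q$, it follows that $b(\theta)A_{QQ'}$ has at least $m+1$ non-zero entries for generic $\theta$.
By Lemma \ref{zoom} and \eqref{step}, it lies in $\N_{Q'}^\R$, a contradiction.
\end{proof}

\begin{lemma}\label{phase}
The set $\N_P^\R$ is invariant under all complex diagonal matrices.
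\end{lemma}
\begin{proof}
It suffices to treat the first coordinate.
Let $P=\{c_1,\dots,c_d\}$, and let $W$ be the component of $S\setminus\bigcup_{k\ge2}c_k$ containing $c_1$.
For another curve $c_1'$ in $W$, its parameter $t'$ is a function of $\tau_1$ near the point $\tau_1^*$ representing $[c_1,c_1']\in AH(W)$.
Set $\alpha=d\tau_1/dt'$ there.

We first choose $c_1'$ so that $\alpha/\bar\alpha$ is not a root of unity.
If $W$ is a once-punctured torus, take generators $c_1,\gamma$ with $\tr c_1=2$, $\tr\gamma=x$ and $\tr c_1\gamma=x+2i$.
Here $x$ is affine in $\tau_1$ with imaginary slope.
The curve $c_1'=c_1\gamma^3$ has trace $\chi(x)=x^3+2ix^2-3x-2i$, and $\alpha\in i\R/\chi'(x)$ at a solution of $\chi(x)=\pm2$.
By the symmetry $x\mapsto-\bar x$, we need only consider
\[
\chi(x)-2=(x+1)q(x)=0,\qquad q(x)=x^2+(2i-1)x-2-2i.
\]
As $\gamma$ is not elliptic, $q(x)=0$, and hence $\chi'(x)^2=(x+1)^2(5+4i)$.
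The algebraic integer $x+1$ divides $q(-1)=-4i$, and $5\pm4i$ are coprime of norm $41$.
Thus $\chi'(x)/\overline{\chi'(x)}$ is not a unit, which proves our assertion.
A four-times-punctured sphere group is commensurable with a once-punctured torus group, its curves corresponding to the squares of those on the torus.
The same computation therefore applies to it, up to real factors.

Let $P'=\{c_1',c_2,\dots,c_d\}$.
Near $\{\tau_1=\tau_1^*\}$ we have
\[
\Phi_P(0,\tau)=\Phi_{P'}\bigl((t',0,\dots,0),(G_1(t'),\tau_2+G_2(t'),\dots,\tau_d+G_d(t'))\bigr)
\]
with $G_k$ holomorphic.
For large $n\in\Z$, define $j_n(\tau')\in L_P$ by $t'=(n+\tau_1'-G_1(0))^{-2}$ and $\tau_k=\tau_k'-G_k(t')$ for $k\geq2$.
Conditions (i) and (ii) of \S\ref{transfer} hold by \eqref{periods} and by Lemma \ref{twist} for $P'$ with $J=\{1\}$.

For $b\in\N_P^\R$, the functions $n^3b_1\tau_1+\sum_{k\ge2}b_k\tau_k$ have no islands.
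Their compositions with $j_n$ converge, up to additive constants, to $-2\alpha b_1\tau_1'+\sum_{k\ge2}b_k\tau_k'$.
The same applies to each $bD$, so $(\alpha b_1,b_2,\dots,b_d)\in\N_{P'}^\R$.

Take an orientation-preserving homeomorphism $\phi$ of the punctured surface $W$ with $\phi(c_1)=c_1'$.
All the pairs $(\phi^jc_1,\phi^{j+1}c_1)$ have the same $\alpha$, and some power $\phi^l$ extends to $S$ by the identity.
Repeating the above $l$ times, we get $(\alpha^lb_1,b_2,\dots,b_d)\in\N^\R_{\phi^lP}=\N^\R_P$.
The real multiples of the powers of $\alpha^l$ are dense in $\C$, and $\N_P^\R$ is closed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{islands}]
A counterexample gives a non-zero vector in some $\N_Q$ by Lemma \ref{zoom}.
By Lemmata \ref{support} and \ref{phase}, $\N_P=\C^d$ for some $P$.
Applying \eqref{step} twice, we see that this holds for every $P$, contradicting Lemma \ref{seed}.
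\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{classification}}
\subsection{Proof of Theorem \ref{main}}
We may assume that $\rho$ has an upper flexible end, and use the notation of \S\ref{slices}.
Call $\rho_Y$ \emph{good} if the fibre over $Y$ contains a bounded open set $U$ which meets $L^\circ$ and whose frontier misses $AH(S)$.
This is an open condition on $QH(\rho)$, by Lemma \ref{fixed}(4) and the closedness of $AH(S)$.

Good points are dense, even with $\nu^-$ fixed.
Indeed, Lemma \ref{cusps} gives cusps over a dense subset of $\T(F)$.
Apply Proposition \ref{islands} to a coordinate function of $\T(F)$ on a small neighbourhood of such a cusp, and intersect the island $(U,p)$ with the fibre through $p$.

Now assume that $\rho=\rho_Y$ is good, and take $p=R_Z(Y)\in U\cap L^\circ$.
Let $A$ be the intersection of the fibre with $AH(S)$.
It is the closed set of groups which agree with $\rho$ on $F$ and have $\hat C$ parabolic.
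Since $U\cap A$ is compact and open in $A$, there is a relatively compact open set $O\subset AH(S)$ with $p\in O$ and $\partial O\cap A=\emptyset$.

Choose mapping classes $\phi_i$, supported on the upper degenerate ends, which take a curve of $\hat C$ in each such end to curves converging projectively to a measure on its ending lamination.
Let $T$ be the product of the Dehn twists along $\hat C$, and let $\{K_i\}$ be a compact exhaustion of $AH(S)$.
Set $g_i=\phi_iT^{N_i}$, where $N_i$ is so large that
\begin{enumerate}[(a)]
\item if $\sigma$ and $g_i^{-1}\sigma$ lie in $K_i$, then $|\tr^2(g_i^{-1}\sigma)(c)-4|<1/i$ for all $c\subset\hat C$;
\item $g_i^{-1}\rho\notin K_i$.
\end{enumerate}
This is possible.
If both $\sigma_N$ and $T^{-N}\sigma_N$ converge, then $\hat C$ is parabolic in the limits by (C3), as in Lemma \ref{twist}.
This gives (a), and together with Lemma \ref{polynomial} it shows that $T^{-N}\phi_i^{-1}\rho$ diverges, which gives (b).

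We claim that $\rho_i=[\nu^-,g_iZ]$ converges to $\rho$, and $g_i^{-1}\rho_i$ to $p$.
Apply Lemma \ref{compact} to the union of $C$, the upper ending laminations of $\rho$, and generic filling laminations of $F$.
With (C1), it shows that the two sequences subconverge, say to $\rho_\infty$ and $p_\infty$.
These limits agree on $F$, the lower invariant of $\rho_\infty$ is $\nu^-$, and the upper invariant of $p_\infty$ is $Z$.

By (a), $\hat C$ is parabolic in $p_\infty$, and $C$ in $\rho_\infty$.
The laminations of $\nu^+$ are null in $\rho_\infty$ by (C3).
Neither they nor the curves of $C$ belong to $\nu^-$, so they are upper.
As $p_\infty|F$ has no upper curves or laminations, $\rho_\infty=\rho_{Y'}$ for some $Y'$, and $p_\infty$ lies in the fibre over $Y'$.
Lemma \ref{fixed} gives $Y'=Y$ and $p_\infty=p$, as claimed.

There is an open neighbourhood $V$ of $\rho$ with $V\cap g_i(\partial O)=\emptyset$ for all large $i$.
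Otherwise, along a subsequence, there would be $\sigma_i\to\rho$ with $g_i^{-1}\sigma_i$ converging to a point of $\partial O$.
This point agrees with $\rho$ on $F$ and has $\hat C$ parabolic by (a), so it lies in $A$, a contradiction.

Thus, for large $i$, the set $V_i=V\cap g_i(O)$ is open and closed in $V$.
It contains $\rho_i$ but, by (b), not $\rho$.
Since $\rho_i\to\rho$, no neighbourhood of $\rho$ in $V$ is connected.

Take quasi-Fuchsian groups $\rho_i'\in V_i$ converging to $\rho$.
If a neighbourhood $V'\subset V$ met $QF(S)$ in finitely many components, one of them would contain infinitely many $\rho_i'$.
It would lie in a single $V_i$ and yet accumulate at $\rho$, which is impossible.
When $\nu^-=X$, we have $\rho_i\in B_X$, and the same argument applies to $B_X$. \qed

\subsection{Proof of Theorem \ref{classification}}
By Theorem \ref{main}, it remains to find a self-bumping point in $QH(\rho)$ when $\rho=[X,\nu^+]$ is a b-group with an isolated parabolic curve $c$ and no flexible end.
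We express the wrapping argument of \cite{AC,Mc,BH} in our coordinates.

The ends adjacent to $c$ are pairs of pants.
Let $W$ be their union along $c$, and fix $Z\in\T(W)$.
Define $\rho_n$ by deleting $c$ from $\nu^+$ and giving $W$ the structure $T_c^nZ$.
By (C1) and (C3)--(C5), $\rho_n\to\rho$.
The lower structures of $\rho_n|W$ are bounded, since annuli in $X$ lift to them.
Lemma \ref{twist} on $W$ therefore gives
\[
\omega_n-n\to w=\tau(Z)-\sigma^*,
\]
where $\sigma^*$ is the coordinate of $\rho|W$ and $\Im\sigma^*<0$.
The group $T_c^n\rho_n$ is the twist of $\rho_n$ by $n-\omega_n$, so it converges to the twist $\rho'$ of $\rho$ by $-w$.
If $\Im\tau(Z)$ is large, the combination theorems show that $\rho'$ is a b-group with upper invariant $\nu^+$.
Hence $\rho'\in QH(\rho)$.

Set $y=-\Im(\sigma^*-w)$.
No quasi-Fuchsian group near $\rho'$ has $\Im\omega=y$ for the curve $c$.
Otherwise, twisting by $\omega-\lfloor\Re\omega\rfloor$ and taking a limit, we would contradict \eqref{wall} on $W$.
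Along $T_c^n\rho_n$ we have $\Im\omega\to\Im w<y$.
On the other hand, the construction of $\rho_n$ applied to $\rho'$ gives a sequence converging to $\rho'$ with $\Im\omega\to y+\Im\tau(Z)>y$.
Approximating both sequences by quasi-Fuchsian groups, we see that $QF(S)$ bumps itself at $\rho'$. \qed

\section{Proof of Theorem \ref{exception}}
\subsection{Symmetric groups}
Let $S$ be the $\Z/5$-cover of the sphere branched at four points with monodromies $1,1,1,2$.
It has genus four.
We call an object \emph{symmetric} if it is invariant under the deck group.
The symmetric points of $\T(S)$ form a disc, compactified by the circle of symmetric projective laminations.

No two of the monodromies sum to $0$, so each curve on the quotient orbifold has connected preimage $c$.
Each side of $c$ has genus two and covers a disc with two cone points.
Hence $S\setminus c$ has a unique symmetric conformal structure $Y_c$, and we write $c$ also for the end invariant $(c,Y_c)$.
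A symmetric end invariant is of this form, or a point of $\T(S)$, or a lamination filling $S$.
Distinct symmetric laminations bind $S$.

The arcs cut out by $c$ from other symmetric curves fall into finitely many isotopy classes.
By (C7), we therefore have the following statement and its mirror image.
\begin{itemize}
\item[($*$)] Suppose that convergent groups have $c$ as an upper parabolic curve, and have symmetric lower parabolic curves with bounded twisting around $c$. Then $c$ is upper in the limit.
\end{itemize}

Fix a symmetric curve $c_0$.
We can choose a symmetric $X\in\T(S)$ such that every quasi-Fuchsian sequence converging to $\rho^0=[X,c_0]$ has lower structures converging to $X$.
Indeed, if this fails for $X$, then by (C3) and (C5) the lower structures of some such sequence tend to $c_0$ on the Thurston boundary.
Let $X$ tend to a symmetric filling lamination $\mu$, so that $[X,c_0]\to[\mu,c_0]$.
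If it failed throughout, a diagonal sequence would converge to $[\mu,c_0]$ with lower structures tending to $c_0$.
By (C4) their shortest curves would tend to $\mu$, which is impossible as $\mu$ crosses $c_0$.

We shall show that $\rho^0$ is the required group.

\subsection{Rigidity of chains}
A \emph{chain} is a finite or infinite sequence of groups $\sigma^0,\sigma^1,\dots$ with the following properties.
\begin{itemize}
\item The lower invariant of $\sigma^0$ is $X$.
\item Consecutive groups $\sigma^j,\sigma^{j+1}$ agree on each side of a symmetric curve $c_j$, which is upper parabolic in $\sigma^j$ and lower parabolic in $\sigma^{j+1}$.
\item If there is a last group, its upper invariant is symmetric.
\end{itemize}

\begin{lemma}\label{chain}
All groups in a chain are symmetric.
\end{lemma}
\begin{proof}
Since $c_j$ binds $S$ with any other symmetric lamination, the common restriction to $S\setminus c_j$ has no lower curve or lamination, as seen in $\sigma^j$, and no upper one, as seen in $\sigma^{j+1}$.
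It is thus quasi-Fuchsian, with structures $Y_j^\pm$.
Let $\delta$ be the supremum of their distances from the $Y_{c_j}$.
We must show that $\delta=0$.

Suppose first that $\delta>0$ is attained, say by $Y_j^-$.
Then $\sigma^j$ is an $e^{2\delta}$-quasi-conformal deformation of a symmetric group.
On the lower Jordan domain of the subgroup for one side of $c_j$, the conjugating map must be a Teichm\"uller map.
This domain meets the limit set, contradicting Lemma \ref{linefield}.
For $Y_j^+$ we use $\sigma^{j+1}$ instead.

Otherwise take indices $j\to\infty$ along which the distances tend to $\delta\in(0,\infty]$.
The centraliser of the deck group has finitely many orbits of symmetric curves, so after changing markings we may assume that $c_j=c$ for these indices.
Twisting $\sigma^j$ and $\sigma^{j+1}$ separately by powers of $T_c$, we make $c_{j\pm1}$ have bounded twisting around $c$ and converge to symmetric laminations crossing $c$.
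Both sequences of groups subconverge by (C2), and $c$ keeps its side by ($*$).
As in the first paragraph, the common restriction of the limits to $S\setminus c$ is quasi-Fuchsian.
Hence $\delta$ is finite and attained in the limit.
The symmetric groups and the conjugating maps also subconverge, and the second paragraph gives a contradiction.
\end{proof}

\subsection{Extracting a chain}
Let $\rho_n=[X,Z_n]\in B_X$ converge to $\rho^0$.
We pass to subsequences freely.
We shall construct mapping classes $g_n^0=1$ and $g_n^{j+1}=g_n^jT_{c_j}^{m_n^j}$, with $|m_n^j|\to\infty$, such that the limits $\rho^j$ of $(g_n^j)^{-1}\rho_n$ form a chain of symmetric groups.
We refer to the marking changed by $(g_n^j)^{-1}$ as \emph{frame $j$}.

Suppose that $\rho^j$ has upper invariant $c=c_j$, and work in frame $j$.
Let $P_n$ be a shortest pants decomposition of $Z_n$.
If $j\ge1$, we assume inductively that a curve of $P_n$ converges projectively to a lamination crossing $c_{j-1}$.

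Suppose first that $c\subset P_n$.
The hyperbolic structures on the sides of $c$ stay bounded, apart from the length of $c$, since $\rho^j$ has no null lamination there.
There are two possibilities, in both of which we stop.
\begin{enumerate}[(A)]
\item The length of $c$ tends to $0$. Then $Z_n$ converges on $S\setminus c$ to $Y_c$ by (C5).
\item For suitable $m_n$, the structures $T_c^{-m_n}Z_n$ converge to some $Z\in\T(S)$. Then $T_c^{-m_n}\rho_n$ converges to a group $\rho^{j+1}$ with upper invariant $Z$.
\end{enumerate}

Suppose next that a curve $\alpha_n$ of $P_n$ crosses $c$, and consider the Hausdorff limit of $P_n$.
By (C4) its minimal components are closed curves.
By (C7) its leaves can spiral only around parabolic curves of $\rho^j$, and the inductive assumption excludes $c_{j-1}$.
Thus the arcs of $P_n\setminus c$ fall into finitely many isotopy classes.
Choose $m_n$ so that $T_c^{-m_n}\alpha_n$ has bounded twisting around $c$.
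Its length in a fixed metric is $O(i(\alpha_n,c))$, so it converges projectively to a lamination $\lambda$ crossing $c$.

This $\lambda$ binds $S$ with the union of $c$ and filling laminations of its sides.
By (C2), $T_c^{-m_n}\rho_n$ converges to a group $\rho^{j+1}$.
Since $m(T_c^{-m_n}Z_n,c)$ is bounded, $c$ is a lower curve of $\rho^{j+1}$ by (C7).

Here and in (B), $|m_n|\to\infty$ because $c$ has changed sides.
Also $\rho^{j+1}$ is a twist of $\rho^j$ along $c$, and so is symmetric.
If its upper invariant lies in $\T(S)$, we are in case (B): the only possible limit of $T_c^{-m_n}Z_n$ on the Thurston boundary is $c$ by (C3), and this is excluded as $\lambda$ crosses $c$.
If its upper invariant is a curve, we continue.
The remaining outcomes are the following.
\begin{enumerate}[(A)]
\setcounter{enumi}{2}
\item We reach a group whose upper invariant is a filling lamination $\mu$.
\item The construction never stops.
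\end{enumerate}

\subsection{Construction of arcs}
We join $Z_n$ to a symmetric point by an arc in $\T(S)$.
In cases (A)--(C) we work in the last frame.
In (A) we use Fenchel--Nielsen coordinates, keeping the length of $c$ tending to $0$ and the sides tending to $Y_c$.
In (B) we take arcs shrinking to $Z$.
In (C) we take Teichm\"uller geodesics to symmetric points tending to $\mu$.
By (C4) and \cite{MM}, the shortest curves along these geodesics tend uniformly to $\mu$.

In (D), set $\gamma_n=g_n^{l}(c_{l})$, where $l=l(n)\to\infty$.
We let $l$ grow so slowly that the length of $\gamma_n$ in $\rho_n$ tends to $0$, and in each frame $j$ the curves $\gamma_n$ tend projectively to $c_j$ with unbounded complexity.
By \cite[Theorem 2.2 and Lemma 6.1]{BBCM1}, if a curve is sufficiently short in $[X,Z_n]$, then $Z_n$ can be joined to a surface on which this curve is short, keeping its length in the groups uniformly bounded.
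We apply this to $\gamma_n$.
We then continue to a symmetric point within the connected set of surfaces on which $\gamma_n$ is short.

We claim that the corresponding arcs in $B_X$ converge to $\rho^0$.
Take arbitrary points $\rho_n'$ on them.
Recall that $T_c^{m_n}\lambda_n/|m_n|\to i(\lambda,c)c$ when $\lambda_n\to\lambda$ and $|m_n|\to\infty$.
Apply this repeatedly to a fixed curve on $X$ crossing $c_0$, and in the reverse order to the curves of bounded length provided by the arcs.
We find that in frame $j$ both $c_{j-1}$ and $c_j$, when defined, are limits of laminations whose lengths in $\rho_n'$ tend to $0$.
By (C1) and (C2), $\rho_n'$ subconverges in each frame to a group $\sigma^j$ in which these curves are parabolic.
In the last frame, if there is one, $\sigma^j$ has the same upper invariant as $\rho^j$ by (C4) and (C5).

In an intermediate frame, all the limits of points of the arcs form a connected compact set containing $\rho^j$.
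By ($*$), the sides of $c_{j-1}$ and $c_j$ are constant on this set.
Thus the $\sigma^j$ form a chain, and $\sigma^0=\rho^0$ by Lemma \ref{chain}.
This proves the claim.

Finally, for symmetric $Z$, the group $[X,Z]$ tends to $\rho^0$ exactly when $Z$ tends to $c_0$, by (C1) and (C3).
The neighbourhoods of $c_0$ in the symmetric disc can be taken connected.
Hence any two sequences in $B_X$ converging to $\rho^0$ have subsequences joined by arcs in $B_X$ converging to $\rho^0$.
By the choice of $X$, the same holds in $QF(S)$, since we can first move the lower structures to $X$ along short arcs.
Therefore neither space bumps itself at $\rho^0$. \qed

\end{document}
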